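\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title[K\"ahler-Ricci flow and integral curvature growth]{Convergence of K\"ahler-Ricci flow with sublogarithmic integral curvature growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g(t)$ solve the normalized K\"ahler-Ricci flow on a Fano manifold $M$ of dimension $n\geq 3$. We prove that if
$$\liminf_{t\to\infty}\frac{1}{\log t}\int_M|Rm(g(t))|^n\,dv_t=0,$$
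then the curvature stays bounded and the flow converges to a smooth K\"ahler-Ricci soliton. The threshold $\log t$ is attained on a Fano threefold whose limit is not an orbifold. The proof rests on a quantitative form of the Hamilton-Tian conjecture, which needs no curvature hypothesis: on every Fano manifold, the Gromov-Hausdorff distance from $(M,g(t))$ to its possibly singular limit is $O(t^{-1/(6n+3)})$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a Fano manifold of complex dimension $n\geq 2$. The normalized K\"ahler-Ricci flow
\begin{equation}\label{flow}
\partial_tg(t)=-Ric(g(t))+g(t),\qquad g(0)\in2\pi c_1(M),
\end{equation}
has a solution for all $t\geq0$ \cite{Cao}. Let $\omega_t$ be its K\"ahler form, and define the Ricci potential $f=f_t$ by $Ric(\omega_t)+\ddb f=\omega_t$ and $\int e^{-f}dv_t=\Vol(M)$. By work of Perelman (see \cite{ST}) and Q.~S.~Zhang \cite{Z1,Z2}, the following hold uniformly in $t$:
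\begin{itemize}
\item[(1)] $|f|+|\nabla f|+|\Delta f|+\diam_{g(t)}(M)\leq C$;
\item[(2)] the Sobolev constant of $g(t)$ is bounded;
\item[(3)] $C^{-1}r^{2n}\leq\Vol B_{g(t)}(x,r)\leq Cr^{2n}$ for $r\leq1$.
\end{itemize}

Fang and Zhang \cite{FZ} showed that a uniform bound on $\int_M|Rm|^ndv_t$ forces subsequential convergence to an orbifold soliton with isolated singularities. For $n\geq3$, Ruan, Zhang and Zhang \cite{RZZ} deduced from the same hypothesis that the curvature is bounded. The Hamilton-Tian conjecture has since been proved, by Tian and Zhang \cite{TZ} for $n\leq3$ and by Chen and Wang \cite{CW} and Bamler \cite{Ba} in general. Thus the flow always subconverges to a K\"ahler-Ricci soliton $(X,h)$ on a $\mathbb Q$-Fano variety. The limit is unique \cite{CSW,HL}, and it can be singular \cite{LTZ,MT}. These results do not say how fast a singularity has to form. We give a lower bound for this speed, and so replace the integral bound of \cite{FZ,RZZ} by a growth condition along a single sequence of times.

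\begin{theorem}\label{main}
Let $g(t)$ solve \eqref{flow} on a Fano manifold of dimension $n\geq3$. If
$$\liminf_{t\to\infty}\frac1{\log t}\int_M|Rm(g(t))|^n\,dv_t=0,$$
then $|Rm(g(t))|$ is uniformly bounded, and as $t\to\infty$ the manifolds $(M,g(t))$ converge in the $C^\infty$ Cheeger-Gromov sense to a smooth compact K\"ahler-Ricci soliton.
\end{theorem}

We derive this from a rate of convergence which holds for every solution. The entropy
$$H(t)=-\frac1{\Vol(M)}\int_Mfe^{-f}dv_t\geq0$$
decreases to a limit $H_\infty$; see \cite{DS} for its algebraic meaning.

\begin{theorem}\label{rate}
Let $g(t)$ be any solution of \eqref{flow}, let $(X,h)$ be its limit, and put $\alpha=1/(6n+3)$. There is a constant $C$ such that, for $t\geq2$,
$$H(t)-H_\infty\leq C\Big(\frac{\log t}t\Big)^2,\qquad d_{GH}\big((M,g(t)),(X,h)\big)\leq Ct^{-\alpha}.$$
If $X$ is singular, then also $\max_M|Rm(g(t))|\geq C^{-1}t^{2\alpha}$.
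\end{theorem}

When the limit is a smooth K\"ahler-Einstein manifold, polynomial convergence was proved by Sun and Wang \cite{SW} with a \L ojasiewicz-Simon inequality, and Lam \cite{La} recently found the precise asymptotics of the potentials. We know of no earlier rate for singular limits. Our proof uses geodesic convexity in place of analyticity.

The function $\log t$ in Theorem \ref{main} cannot be replaced by one of faster growth, even if one only asks for the orbifold limit of \cite{FZ}.

\begin{theorem}\label{sharp}
Let $M$ be the blow-up of a smooth quadric threefold along a general twisted cubic. Every solution of \eqref{flow} on $M$ satisfies
$$C^{-1}\log t\leq\int_M|Rm(g(t))|^3\,dv_t\leq C\log t\qquad(t\geq2).$$
Its limit $(X,h)$ is singular, and no singular point is an orbifold point of $h$.
\end{theorem}

We have such an example only for $n=3$. In Theorem \ref{rate}, the power $t^{-2}$ is optimal (Remark \ref{opt}). We do not know whether the logarithm there can be removed, and we do not expect $\alpha$ to be optimal.

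Section 2 proves the decay of the entropy. Theorems \ref{rate}, \ref{main} and \ref{sharp} are then proved in Sections 3, 4 and 5. The letters $C,c,A$ denote positive constants which may depend on the solution but not on $t$.

\section{Main Estimates}

We write Hermitian metrics on $-K_M$ as weights $\varphi$, so that $e^{-\varphi}$ is a volume form. Put
$$\MA(\varphi)=\frac{(\ddb\varphi)^n}{(2\pi)^nc_1(M)^n},\qquad\mathcal L(\varphi)=-\log\int e^{-\varphi},\qquad\nu_\varphi=e^{\mathcal L(\varphi)-\varphi}.$$
Choose $\varphi_t$ with $\ddb\varphi_t=\omega_t$ and $\partial_t\varphi_t=f$. Then $\nu=\nu_{\varphi_t}=e^{-f}\MA(\varphi_t)$ is a probability measure, $H=-\int f\,d\nu$, and
\begin{equation}\label{evol}
\partial_tf=\Delta f+f+H,\qquad\partial_t\nu=-(f+H)\nu,\qquad\frac d{dt}\mathcal L(\varphi_t)=-H.
\end{equation}
Here $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ is half of the Riemannian Laplacian $\Delta_g$. In this section $|\nabla u|^2=g^{i\bar j}u_iu_{\bar j}$.

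We use two results of Chen and Wang. Their hypotheses are bounds on the Sobolev constant, the inverse volume, the Ricci potential and the scalar curvature. These bounds persist when the metric and the polarization are multiplied by a positive integer, so the results hold at every small scale. Let $v(x,r)$ be the volume of $B(x,r)$ divided by that of a Euclidean $r$-ball, and let $\Theta(x)=\lim_{r\to0}v(x,r)$ be the density.

\smallskip
\noindent{\bf(A)} (\cite[Theorem 1.2 and \S\S2, 5]{CW}.) If $t_i\to\infty$ and $0<r_i\leq1$, then $(M,r_i^{-2}g(t_i),x_i)$ subconverges in the pointed Gromov-Hausdorff sense, and volumes converge. The K\"ahler structures converge smoothly away from a closed singular set of real codimension at least $4$. A point is regular if and only if its density is $1$, and tangent cones are metric cones. If $r_i\to0$, the limit is Ricci-flat, and it is a metric cone with vertex $x$ whenever $v(x,\cdot)$ is constant. A cone of this kind which splits off a line splits off $\C$.

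\smallskip
\noindent{\bf(B)} (\cite[Theorems 1.3, 1.5, 1.6]{CW}; see also \cite[\S3.2]{CSW} and \cite{TZ}.) There is a multiple $L=-kK_M$, with metric $e^{-k\varphi_t}$, as follows. Let $\Phi_m$ be the vector formed by a basis of $H^0(M,L^m)$ which is orthonormal for $m^n\int|s|^2d\nu$. Then
\begin{equation}\label{pc0}
C^{-1}\leq|\Phi_m|\leq C,\qquad|\nabla\Phi_1|\leq C\qquad(m\geq1,\ t\geq2).
\end{equation}
Along a sequence $t_i\to\infty$, the images of the embeddings $\Phi_1:M\to\PP^N$ converge in the Hilbert scheme to a normal klt variety $X$ with $\mathcal O_X(1)=-kK_X$. It is the Gromov-Hausdorff limit, its smooth locus $X_{\rm reg}$ is the regular set, and the limit metric $h$ is a K\"ahler-Ricci soliton.

\smallskip
Fix such a sequence. Let $f_X$ and $\nu_X=e^{-\varphi_X}$ be the limits of $f$ and $\nu$ on $X_{\rm reg}$. Then $f_X$ is bounded, $\nu_X=e^{-f_X}\MA(\varphi_X)$, both measures have mass one, and $H_\infty=-\int f_X\,d\nu_X$.

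\begin{proposition}\label{decay}
Put $S(t)=\int|\nabla\nabla f|^2d\nu$, where $\nabla\nabla f$ is the $(2,0)$-part of the Hessian. For $t\geq2$,
$$H(t)-H_\infty+\int_t^\infty S\leq C\Big(\frac{\log t}t\Big)^2.$$
\end{proposition}

We shall construct a weight on $M$ which is $\eta$-close to minimizing the entropy and lies within $C\log(1/\eta)$ of $\varphi_0$. We then compare the flow with geodesics issuing from that weight. The first lemma relates $S$ to $H$ and shows that the flow is almost a subgeodesic. Put
$$Q=\partial_t^2\varphi_t-|\nabla\partial_t\varphi_t|^2=\Delta f-|\nabla f|^2+f+H.$$

\begin{lemma}\label{Q}
We have $H'\leq0$ and, for $t\geq1$,
$$\int_t^\infty S\leq C\big(H(t/2)-H_\infty+e^{-t/2}\big),\qquad\min_MQ(t)\geq-C\Big(\int_{t-1}^tS\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
The operator $Pu=-\Delta u+g^{i\bar j}f_iu_{\bar j}$ is self-adjoint on $L^2(\nu)$. The weighted Bochner formula reads $\|\bar\nabla\bar\nabla u\|^2=\langle P(P-1)u,u\rangle$, so $P\geq1$ on functions of mean zero \cite{Fu}. Take $u=f+H$. Then $Q=(1-P)u$, and \eqref{evol} gives $-H'=\langle(P-1)u,u\rangle\geq0$. Expanding in eigenfunctions, we get
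\begin{equation}\label{spec}
S=\|Q\|^2+|H'|,\qquad\|Q\|^2\leq\|\nabla Q\|\,|H'|^{1/2}.
\end{equation}
The standard evolution equations for $\Delta f$ and $|\nabla f|^2$ give
\begin{equation}\label{Qev}
(\partial_t-\Delta)Q=Q+|\nabla\nabla f|^2+H'.
\end{equation}
Since $Q$, $f$ and $\nabla f$ are bounded, \eqref{spec} and \eqref{Qev} imply
$$\frac d{dt}\|Q\|^2\leq-\|\nabla Q\|^2+C\|Q\|^2+C|H'|\leq-\|Q\|^2+C'|H'|.$$
Hence $\|Q(t)\|^2$ and $\int_t^\infty\|Q\|^2$ are at most $C(H(t/2)-H_\infty+e^{-t/2})$. This proves the first estimate.

By \eqref{Qev}, the function $-e^{t-1-s}Q(s)-\int_{t-1}^s|H'|$ is a subsolution of the heat equation for $s\in[t-1,t]$. Moser iteration, using (1) and (2), bounds its maximum at time $t$ by the space-time $L^2$-norm of its positive part. With \eqref{spec} this gives the second estimate.
\end{proof}

Let $\Sigma\subset\C^{N+1}$ be the unit circle bundle of $\mathcal O(-1)|_{X_{\rm reg}}$ for the metric dual to $e^{-k\varphi_X}$. A section of $\mathcal O_X(m)$ is a homogeneous function on the cone over $X$, and its norm is its modulus on $\Sigma$. By \eqref{pc0}, $C^{-1}\leq|Z|\leq C$ on $\Sigma$. The next proof adapts the iterated use of Skoda's theorem by which Guo, Ko\l odziej, Song and Sturm \cite{GKSS} obtain H\"older estimates.

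\begin{lemma}\label{ext}
For all large $m$ there is a vector $F_m$ of homogeneous polynomials of degree $m$ such that $C^{-1}\leq|F_m|\leq C$ on the $m^{-A}$-neighborhood of $\Sigma$ in $\C^{N+1}$. The constants do not depend on $m$.
\end{lemma}

\begin{proof}
Let $a=\lfloor m/(n+2)\rfloor\geq1$. Write $L^m=K_M\otimes(L^a)^{n+2}\otimes E$. Then $E$ is a positive multiple of $-K_M$, and we give it the same multiple of the weight $\varphi_t$. By Skoda's division theorem (\cite{Sk}; see \cite[\S2]{GKSS} for the global form), each $s\in H^0(L^m)$ equals $\sum_js_j\Phi_{a,j}$ with $s_j\in H^0(L^{m-a})$ and
$$\int\sum_j|s_j|^2\,|\Phi_a|^{-2n-2}d\nu\leq(n+1)\int|s|^2\,|\Phi_a|^{-2n-4}d\nu.$$
By \eqref{pc0}, the multiplication map from the Hilbert space $H^0(L^{m-a})\otimes H^0(L^a)$ to $H^0(L^m)$ therefore has a right inverse of norm at most $C$. In other words,
$$\Phi_m=B_m(\Phi_{m-a}\otimes\Phi_a)$$
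for a matrix $B_m$ of operator norm at most $C$. Along a diagonal subsequence of $t_i$, these identities and the bounds $C^{-1}\leq|\Phi_m|\leq C$ pass to $X_{\rm reg}$. The limit sections, still written $\Phi_m$, extend to $X$ by normality.

Choose $m_0\geq2$ so that sections of $\mathcal O_X(m)$ are restrictions of polynomials for $m\geq m_0$. For $m_0\leq m<(n+2)m_0$, let $F_m$ be any homogeneous polynomial extension of $\Phi_m$. For larger $m$, put $F_m=B_m(F_{m-a}\otimes F_a)$. Then $F_m=\Phi_m$ on $\Sigma$. We claim that, for large $A$,
$$|F_m(Z')-F_m(Z)|\leq m^A|Z'-Z|\quad\text{if }Z\in\Sigma,\ |Z'-Z|\leq m^{-A}.$$
This is clear in the initial range. Beyond it, $a$ and $m-a$ lie in $[m_0,(1-c)m]$ with $c=1/(2n+4)$. By induction, the left side is at most $C(1-c)^Am^A|Z'-Z|$, with $C$ independent of $A$. This proves the claim, and the lemma follows on replacing $A$ by $A+1$.
\end{proof}

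\begin{lemma}\label{test}
Given $K$, there is a constant $C$ with the following property. For every small $\eta>0$ there is a smooth, positively curved weight $\psi$ on $-K_M$ such that $\|\psi-\varphi_0\|_\infty\leq C\log(1/\eta)$ and
\begin{equation}\label{slope}
\log\int e^{-w}\MA(\psi)+\int w\,d\nu_\psi\geq-H_\infty-\eta
\end{equation}
for all measurable functions $w$ with $|w|\leq K$.
\end{lemma}

\begin{proof}
On $X$, the weight $\varphi_X$ satisfies \eqref{slope} with $\eta=0$, by Jensen's inequality. We transplant it to a nearby copy of $M$.

\emph{Step 1: a degeneration.} The point $[X]$ lies in the closure of the $GL_{N+1}$-orbit of a fixed embedding $M\subset\PP^N$. Curve selection gives a flat family $\mathcal Y=\bigcup Y_z$ over a smooth algebraic curve with local coordinate $z$, such that $Y_0=X$ and $Y_z=\sigma(z)M$ for $z\neq0$, where $\|\sigma(z)^{\pm1}\|\leq|z|^{-A}$. We only consider small $z$. By \L ojasiewicz's distance inequality, $Y_z$ lies within distance $C|z|^c$ of $X$. The total space is normal because its fibres are. The divisor classes $\mathcal O(1)$ and $-kK_{\mathcal Y}$ agree away from the prime principal divisor $X$, so they agree near $X$. We fix an isomorphism between them.

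Choose a linear projection $\Pi$ to $\PP^n$ whose center misses $X$. Then
$$\chi=\tfrac1k\log|\Pi Z|^2,\qquad\chi_{FS}=\tfrac1k\log|Z|^2$$
are weights on $-K_{Y_z}$ with uniformly bounded difference. Let $\mu_z$ be the volume form $e^{-\chi}$ on $Y_z$.

The map $(\Pi,z)$ is finite on $\mathcal Y$ and \'etale at a general point of $X$. Hence there is a homogeneous polynomial $\mathfrak d(x,z)$ in $x$, with coefficients holomorphic in $z$ and $\mathfrak d(\cdot,0)\not\equiv0$, over whose nonvanishing locus the map is \'etale. Let $\varrho$ be the Fubini-Study norm of $\mathfrak d(\cdot,0)$, pulled back by $\Pi$. We claim that, for some $\epsilon\in(0,1/2)$ and all small $z$,
\begin{equation}\label{klt}
\int_{Y_z}\varrho^{-2\epsilon}d\mu_z\leq C.
\end{equation}
Let $B\subset\mathcal Y$ be the divisor of $\mathfrak d(\Pi\,\cdot,0)$, and choose $\epsilon$ so that $(X,\epsilon B|_X)$ is klt. This settles $z=0$. By inversion of adjunction \cite[Theorem 5.50]{KM}, $(\mathcal Y,X+\epsilon B)$ is plt near $X$. So the central fibre of a log resolution is covered by finitely many polydiscs in which $z=\prod_{j=0}^nx_j^{b_j}$ with $b_0>0$, and
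$$\varrho^{-2\epsilon}\mu_z\wedge\Big|\frac{dz}z\Big|^2\leq C\prod_{j=1}^n|x_j|^{2c_j}\,\Big|\bigwedge_{j=0}^n\frac{dx_j}{x_j}\Big|^2,\qquad c_1,\dots,c_n>0.$$
Here the strict transform of $X$, when present, is $\{x_0=0\}$. A fibre projects to $(x_1,\dots,x_n)$ with at most $b_0$ sheets, and on each sheet the density of $\varrho^{-2\epsilon}\mu_z$ is at most $C\prod_{j\geq1}|x_j|^{2c_j-2}$. This proves \eqref{klt}.

\emph{Step 2: comparison of fibres.} Let $\delta>0$ be small, and put $X_\delta=X\cap\{\varrho>\delta\}$. Over $\{\varrho>\delta\}\times\{|z|<c\delta\}$, the map $(\Pi,z)$ is an unramified covering. Since the disc is contractible, there are biholomorphisms
$$\iota_z:X_\delta\to Y_z\cap\{\varrho>\delta\},\qquad\iota_0=\mathrm{id},$$
which commute with $\Pi$ and are holomorphic in $z$. They preserve $\mathcal O(1)=\Pi^*\mathcal O(1)$ and $\chi$. The map $z\mapsto\iota_z(x)$ takes values in a bounded part of an affine fibre of $\Pi$, so Cauchy's estimate gives $\operatorname{dist}(\iota_zx,x)\leq C|z|/\delta$. Moreover $\iota_z^*\mu_z=|R_z|^2\mu_0$, where $R_z$ is holomorphic in $z$ and $R_0=1$; it is a $k$-th root of a ratio of nonvanishing pluricanonical forms. By \eqref{klt}, $R_z$ is bounded in $L^2(X_\delta,\mu_0)$. Cauchy's estimate in this Hilbert space gives
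\begin{equation}\label{meas}
\|R_z-1\|_{L^2(X_\delta,\mu_0)}\leq C|z|/\delta.
\end{equation}

\emph{Step 3: gluing.} Choose a function $\zeta$ on $\PP^n$ with $|\zeta|\leq1$ and $|\nabla^2\zeta|\leq C\delta^{-2}$, equal to $-1$ on $\{\varrho\leq2\delta\}$ and to $1$ on $\{\varrho\geq3\delta\}$. Then $\delta\chi+\delta^4\zeta$ is plurisubharmonic (psh). Take $m=\lceil\delta^{-5}\rceil$ and $z=\delta^{A'}$, with $A'$ large and fixed. Identify $X_\delta$ with its image under $\iota_z$. By Lemma \ref{ext} and Step 2, the psh weight $\psi_m=\frac1{km}\log|F_m|^2$ is smooth on $Y_z$ and satisfies
$$|\psi_m-\chi|\leq C\ \text{ on }Y_z,\qquad|\psi_m-\varphi_X|\leq C\delta^5\ \text{ on }X_\delta.$$
On $X_\delta$, let $\psi'$ be a regularized maximum of the psh weights
$$(1-\delta)\psi_m+\delta\chi\qquad\text{and}\qquad(1-\delta)\varphi_X+\delta\chi+\delta^4\zeta,$$
equal to the true maximum wherever they differ by at least $\delta^4/2$. It equals the first weight where $\varrho\leq2\delta$, and so extends to a smooth psh weight on $Y_z$. It equals the second on $X_{3\delta}$.

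Put $\psi=(1-\delta)\psi'+\delta\chi_{FS}$. This weight is smooth and positively curved, and $|\psi-\chi_{FS}|\leq C$. On $X_{3\delta}$,
$$|\psi-\varphi_X|\leq C\delta,\qquad\MA(\psi)\geq(1-\delta)^{2n}\MA(\varphi_X).$$
By \eqref{klt}, the set $\{\varrho\leq3\delta\}$ has mass at most $C\delta^{2\epsilon}$ for each of $\nu_\psi$, $\nu_X$ and $\MA(\varphi_X)$. Together with \eqref{meas}, this shows that $\nu_\psi-\nu_X$ has total variation at most $C\delta^{2\epsilon}$ on $X_{3\delta}$. Given $w$ on $Y_z$ with $|w|\leq K$, apply Jensen's inequality on $X$ to the function equal to $w$ on $X_{3\delta}$ and to $0$ elsewhere. We obtain \eqref{slope} with $\eta=C\delta^{2\epsilon}$.

Finally, pull $\psi$ back to $M$ by $\sigma(z)$. After adding a constant, which does not affect \eqref{slope}, we have $\|\psi-\varphi_0\|_\infty\leq C\log(1/|z|)\leq C'\log(1/\eta)$.
\end{proof}

The gradient flow of a convex function $F$ on a Hilbert space satisfies $|\nabla F(x_t)|^2\leq|\nabla F(y)|^2+|x_0-y|^2/t^2$ for every $y$ \cite[Chapter 4]{AGS}. The following proof is modelled on that inequality, with the squared distance replaced by an exponential action.

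\begin{proof}[Proof of Proposition \ref{decay}]
Fix a large time $T$. Apply Lemma \ref{test} with $K=1+\sup_{M\times[0,\infty)}|f|$ and $\eta=T^{-2}$. Put $D=2+\|\psi-\varphi_0\|_\infty\leq C\log T$. For $t\geq D$, let $(\gamma_s)_{0\leq s\leq t}$ be Chen's weak geodesic \cite{Ch} from $\psi$ to $\varphi_t$. It is $C^1$, and it dominates every subgeodesic whose end values lie below $\psi$ and $\varphi_t$. Let $w_0$ and $w$ be its velocities at $s=0$ and $s=t$. Both are bounded by $\|\varphi_t-\psi\|_\infty/t\leq K$.

\begin{claim}
The function $I(t)=\int e^{-w}\MA(\varphi_t)$ equals $\int e^{-w_0}\MA(\psi)$. It is locally Lipschitz, and $tI'=\int(w-f)e^{-w}\MA(\varphi_t)$.
\end{claim}

\begin{proof}
We follow Chen's computation of the first variation of the distance. Rescale $s$ to $[0,1]$, and let $\gamma=\gamma^\varepsilon(s,t)$ be the smooth $\varepsilon$-geodesics from $\psi$ to $\varphi_t$. They solve
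$$(D_s\partial_s\gamma)\MA(\gamma)=\varepsilon\MA(\varphi_0),\qquad D_sU=\partial_sU-\operatorname{Re}\,g_\gamma^{i\bar j}U_i(\partial_s\gamma)_{\bar j}.$$
They are bounded in $C^1$, locally uniformly in $t$, and converge in $C^1$ to the geodesics \cite{Ch}. The maximum principle for the linearized equation gives $|\partial_t\gamma|\leq K$. We have $\partial_s\int U\MA(\gamma)=\int D_sU\MA(\gamma)$, the same formula in $t$, and $D_t\partial_s\gamma=D_s\partial_t\gamma$. Take $U=e^{-\partial_s\gamma/t}$. Then $\int U\MA(\gamma)$ is independent of $s$ up to $O(\varepsilon)$, and so is $\int\partial_s\gamma\,U\MA(\gamma)$. Integrating by parts in $s$,
\begin{align*}
\frac d{dt}\int_0^1\!\!\int U\MA(\gamma)\,ds&=\int_0^1\!\!\int\Big(\frac{\partial_s\gamma}{t^2}-\frac{D_s\partial_t\gamma}t\Big)U\MA(\gamma)\,ds\\
&=\frac1t\int\Big(\frac{\partial_s\gamma}t-f\Big)U\MA(\gamma)\Big|_{s=1}+O(\varepsilon).
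\end{align*}
Integrate in $t$ and let $\varepsilon\to0$.
\end{proof}

Define
$$G(t)=t\log I+\mathcal L(\varphi_t)-\mathcal L(\psi)+tH(t),\qquad y=w-f+\log I.$$
Then $|y|\leq3K$ and $\int e^{-y}d\nu=1$, so $\bar y(t)=\max_My\geq0$. By Berndtsson's theorem \cite{Bn}, $\mathcal L(\gamma_s)$ is convex in $s$. Comparing its increment with its derivatives at the two ends, and using \eqref{slope}, we get
\begin{align}
G/t&\leq\int y\,d\nu=\int(y-1+e^{-y})\,d\nu,\label{up}\\
G/t&\geq\log I+\int w_0\,d\nu_\psi+H(t)\geq H(t)-H_\infty-\eta.\label{low}
\end{align}
The claim gives
\begin{equation}\label{act}
(t\log I)'=\int ye^{-y}d\nu=-\int\big(1-(1+y)e^{-y}\big)d\nu\leq0.
\end{equation}
By \eqref{evol}, $G'=(t\log I)'+tH'\leq(t\log I)'$. The nonnegative functions $y-1+e^{-y}$ and $1-(1+y)e^{-y}$ vanish at $0$, and the ratio of their derivatives is $(e^y-1)/y$, which is at most $e^{\bar y}$ on $(-\infty,\bar y]$. So \eqref{up} and \eqref{act} yield $G'\leq-e^{-\bar y}G/t$. Since $G(D)\leq3KD$,
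\begin{equation}\label{gron}
G(T)\leq3KD\exp\Big(-\int_D^Te^{-\bar y(t)}\frac{dt}t\Big).
\end{equation}

First use $\bar y\leq3K$. With $a=e^{-3K}/4$, \eqref{low} and \eqref{gron} give
$$H(T)-H_\infty\leq T^{-2}+C(D/T)^{1+4a}\leq CT^{-1-2a}$$
for all large $T$. Put $\beta(s)=\max\{0,-\min_MQ(s)\}$. Lemma \ref{Q} and the Cauchy-Schwarz inequality now give $\int_t^{2t}\beta\leq Ct^{-a}$. Hence $\int_0^ts\beta(s)\,ds\leq Ct^{1-a}$ for $t\geq2$.

We use this to improve the bound on $\bar y$. Let $\kappa''=\beta$ on $[0,t]$, with $\kappa(0)=-D$ and $\kappa(t)=0$. By the definition of $Q$, the path $\varphi_s+\kappa(s)$ is a subgeodesic. It lies below $\gamma_s$, with equality at $s=t$. Therefore
$$w-f\leq\kappa'(t)=\frac1t\Big(D+\int_0^ts\beta(s)\,ds\Big)\leq\frac Dt+Ct^{-a}.$$
Also $\log I\leq KD/t$, by \eqref{act}. Thus $\bar y\leq C(D/t+t^{-a})$ and $\int_D^T\bar y\,dt/t\leq C$. Inserting $e^{-\bar y}\geq1-\bar y$ in \eqref{gron}, we find
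\begin{equation}\label{final}
G(T)/T\leq C(D/T)^2\leq C'(\log T/T)^2.
\end{equation}
The proposition follows from \eqref{low} and Lemma \ref{Q}.
\end{proof}

\section{Proof of Theorem \ref{rate}}

Proposition \ref{decay} controls the motion of the metric only in $L^2$. We pass to distances by means of the heat semigroup $P_\tau=e^{\tau\Delta_g}$ of a fixed time slice $g=g(t)$. From now on gradients are Riemannian. The first estimate below is a Kato bound; integral estimates of this kind along the flow go back to \cite{TQZ}.

\begin{lemma}\label{heat}
Put $V_\tau(u)=\frac1{2\tau}\big(P_\tau(u^2)-(P_\tau u)^2\big)$. For small $\tau$, uniformly in $t$,
\begin{gather}
\int_0^\tau P_\sigma|Ric|\,d\sigma\leq C\sqrt\tau,\label{kato}\\
(1-C\sqrt\tau)|\nabla P_\tau u|^2\leq V_\tau(u)\leq(1+C\sqrt\tau)P_\tau|\nabla u|^2.\label{var}
\end{gather}
\end{lemma}

\begin{proof}
By (2), the heat kernel is at most $C\tau^{-n}e^{-d^2/5\tau}$ for $\tau\leq1$. For a cutoff function $\zeta$, two integrations by parts give
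$$\int\zeta^2|\partial\bar\partial f|^2dv\leq C\int\big(\zeta^2(\Delta f)^2+|\nabla\zeta|^2|\nabla f|^2\big)dv.$$
With (1) and (3), this yields $\int_{B(x,r)}|Ric|\,dv\leq Cr^{2n-1}$. Hence $P_\sigma|Ric|\leq C\sigma^{-1/2}$, which proves \eqref{kato}.

Bochner's formula gives $(\partial_\tau-\Delta_g)|\nabla P_\tau u|\leq|Ric|\,|\nabla P_\tau u|$. By the Feynman-Kac formula and the Cauchy-Schwarz inequality,
$$|\nabla P_\tau u|^2\leq\big(e^{\tau(\Delta_g+2|Ric|)}1\big)\,P_\tau|\nabla u|^2\leq(1+C\sqrt\tau)P_\tau|\nabla u|^2.$$
The last step follows from \eqref{kato} and Duhamel's formula. Applying this to the integrand in $V_\tau(u)=\frac1\tau\int_0^\tau P_\sigma|\nabla P_{\tau-\sigma}u|^2d\sigma$ gives both inequalities in \eqref{var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
The entropy estimate is part of Proposition \ref{decay}. Let $\tilde g(t)$ be the pull-back of $g(t)$ by the flow of $-\frac12\nabla f$. Then $-\partial_t\tilde g$ is the pull-back of the trace-free tensor $\nabla\nabla f+\bar\nabla\bar\nabla f$. So the metrics $\tilde g(t)$ share one volume form. Summing Proposition \ref{decay} over dyadic intervals gives
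$$\int_t^\infty\|\partial_s\tilde g\|_{L^2}\,ds\leq Ct^{-1/2}\log t\leq C'r^{3n+1},\qquad r=t^{-\alpha}.$$

Let $P^s_\tau$ be the heat semigroup of $\tilde g(s)$. By Duhamel's formula,
$$\frac d{ds}\langle P^s_\tau u_1,u_2\rangle=\int_0^\tau\!\!\int\partial_s\tilde g\big(\nabla P^s_\sigma u_1,\nabla P^s_{\tau-\sigma}u_2\big)\,dv\,d\sigma.$$
The spectral theorem gives $\|\nabla P_\sigma u\|_2\leq\sigma^{-1/2}\|u\|_2$. The first inequality in \eqref{var} gives $\|\nabla P_\sigma u\|_\infty\leq C\sigma^{-(n+1)/2}\|u\|_2$. Using the latter bound for the factor whose time is at least $\tau/2$, we get $\|\partial_sP^s_\tau\|_{L^2\to L^2}\leq C\tau^{-n/2}\|\partial_s\tilde g\|_2$.

Fix $t'>t$, with $t$ large. Unprimed objects refer to $\tilde g(t)$, and primed ones to $\tilde g(t')$. For $\tau=r^2$ we have shown that
\begin{equation}\label{op}
\|P_\tau-P'_\tau\|_{L^2\to L^2}+\|P_{2\tau}-P'_{2\tau}\|_{L^2\to L^2}\leq Cr^{2n+1}.
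\end{equation}
Let $u=d'(p,\cdot)$ for a point $p$. By \eqref{var}, $V'_\tau(u)\leq1+Cr$. Since $u$ is bounded, \eqref{op} gives $\|V_\tau(u)-V'_\tau(u)\|_2\leq Cr^{2n+1}$. As $\|P_\tau\|_{L^2\to L^\infty}\leq Cr^{-n}$, two more applications of \eqref{var} yield
\begin{equation}\label{lip}
|\nabla P_{2\tau}u|^2\leq(1+Cr)P_\tau V_\tau(u)\leq1+C'r.
\end{equation}
The Gaussian bound gives $|P'_{2\tau}u-u|\leq Cr$. By \eqref{op}, it follows that $|P_{2\tau}u-u|\leq(C+\Lambda)r$ outside a set of volume at most $C\Lambda^{-2}r^{4n}$, for any $\Lambda>0$.

Let $p$ range over an $r$-net for $d'$ with at most $Cr^{-2n}$ points. The exceptional sets have total volume at most $C\Lambda^{-2}r^{2n}$. If $x_1,x_2$ lie outside them, choose $p$ with $d'(p,x_1)\leq r$. Then \eqref{lip} gives
$$d'(x_1,x_2)\leq u(x_2)-u(x_1)+2r\leq d(x_1,x_2)+(C+2\Lambda)r.$$
The same argument applies with the two metrics interchanged. For a large fixed $\Lambda$, (3) shows that the complement of all the exceptional sets is $r$-dense for both metrics. Thus $d_{GH}((M,g(t)),(M,g(t')))\leq Cr$. Letting $t'=t_i\to\infty$ proves the second estimate.

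Now let $q\in X$, and let $x_t\in M$ correspond to $q$ under these Gromov-Hausdorff approximations. The rate has the following consequence.
\begin{itemize}
\item[$(*)$] If $r_i\to0$ and $t_i^{-\alpha}/r_i\to0$, then $(M,r_i^{-2}g(t_i),x_{t_i})$ subconverges to a tangent cone of $X$ at $q$.
\end{itemize}
Suppose that $\max|Rm(g(t_i))|=o(t_i^{2\alpha})$ for some $t_i\to\infty$. We can then choose $r_i$ as in $(*)$ with $r_i^2\max|Rm(g(t_i))|\to0$. The resulting cone is a smooth flat manifold, so it is $\C^n$, and $q$ is regular. This proves the last assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that a nontrivial flat cone cannot occur at a small scale. The obstruction to Stein fillings that we use is familiar in symplectic topology; compare \cite{EKP}.

\begin{lemma}\label{flat}
Let $n\geq3$, $t_i\to\infty$ and $r_i\to0$. Suppose that $(M,r_i^{-2}g(t_i),x_i)$ converges to a metric cone $C(Z)$ based at its vertex, and that
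$$\int_{B(x_i,2r_i)\setminus B(x_i,r_i)}|Rm(g(t_i))|^n\,dv_{t_i}\to0.$$
Then $C(Z)=\C^n$.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from the vertex. By \cite[Proposition 2.1]{FZ}, smallness of $\int|Rm|^n$ on a ball bounds the harmonic radius at its center below by a fixed multiple of the radius. So all points of $\{1<\rho<2\}$ have density one. By (A) the convergence is smooth there, and this annulus is flat. Hence the cone is smooth and flat away from its vertex. Each component of $Z$ is $S^{2n-1}/\Gamma$, with $\Gamma\subset U(n)$ acting freely.

For large $i$, the image of $\{\rho=1\}$ under the approximating diffeomorphisms bounds a connected, strictly pseudoconvex domain $U_i\subset M$. It contains $x_i$ and has $g(t_i)$-diameter $O(r_i)$. By Gray's stability theorem, the contact structure on $\partial U_i$ is the standard one of $Z$. By \eqref{pc0}, some section of the ample bundle $L$ has no zero on $\overline U_i$. So $\overline U_i$ lies in an affine variety and is a Stein domain.

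A Stein domain has a handle decomposition with indices at most $n$. Dually, $\overline U_i$ is obtained from its boundary by attaching cells of dimension at least $n\geq3$. Thus $Z=S^{2n-1}/\Gamma$ is connected, and $\pi_1(\partial U_i)\to\pi_1(\overline U_i)$ is an isomorphism. The universal cover of $\overline U_i$ is therefore an exact symplectic filling of the standard contact sphere. By the theorem of Eliashberg, Floer and McDuff \cite[Theorem 1.5]{Mc}, such a filling is diffeomorphic to a ball. Comparing Euler characteristics gives $1=|\Gamma|\,\chi(\overline U_i)$, so $\Gamma$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ has a singular point $q$, and take $x_t$ as in $(*)$. There are $\varepsilon,r_0>0$ such that
$$\int_{B(x_t,2r)\setminus B(x_t,r)}|Rm(g(t))|^n\,dv_t\geq\varepsilon\qquad\text{whenever }t^{-\alpha/2}\leq r\leq r_0.$$
Otherwise $(*)$ and Lemma \ref{flat} would give a Euclidean tangent cone at $q$, contrary to (A). The interval $[t^{-\alpha/2},r_0]$ contains at least $\frac\alpha2\log_2t-C$ dyadic radii, and the corresponding annuli are disjoint. Hence
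\begin{equation}\label{log}
\int_M|Rm(g(t))|^n\,dv_t\geq c\log t
\end{equation}
for all large $t$, contrary to the hypothesis.

So $X$ is smooth. By (A) and (B), every sequence of times tending to infinity has a subsequence along which the convergence to the soliton $(X,h)$ is smooth. In particular, the curvature is uniformly bounded.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

In this section $M$ is K-semistable. Let $E$ be the Monge-Amp\`ere energy, whose differential is $\MA$. By a theorem of C.~Li \cite{Li}, the Ding functional $\mathcal D=\mathcal L-E$ is bounded below. Along the flow, $\frac d{dt}\mathcal D(\varphi_t)=-H-\int f\MA(\varphi_t)\leq-H$. Hence $H_\infty=0$, so $f_X=0$ and $h$ is K\"ahler-Einstein. It also follows that
\begin{equation}\label{ding}
E(\varphi_t+u)-E(\varphi_t)\leq-\log\int e^{-u}d\nu+C
\end{equation}
for all continuous $\omega_t$-psh functions $u$, with $C$ independent of $t$.

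\begin{lemma}\label{poly}
For large $T$, $\max_M|Rm(g(T))|\leq T^A$.
\end{lemma}

\begin{proof}
We use the notation of the proof of Proposition \ref{decay}, at $t=T$. Apply \eqref{slope} to $w_0/2$, and insert the result in the first inequality of \eqref{low}. By \eqref{final},
$$\log\int e^{-w_0}\MA(\psi)-2\log\int e^{-w_0/2}\MA(\psi)\leq C(\log T/T)^2.$$
Since $|w_0|\leq K$, the variance of $w_0$ for $\MA(\psi)$ satisfies a bound of the same form. Let $\bar w$ be its mean. Darvas's distance $d_1$ is the $L^1$-norm of the initial velocity of the unit-time geodesic, and it satisfies
$$\int|\varphi-\varphi'|\,(\MA(\varphi)+\MA(\varphi'))\leq Cd_1(\varphi,\varphi')$$
\cite{Da}. Thus $d_1(\psi,\varphi_T-T\bar w)\leq C\log T$, while $d_1(\varphi_0,\psi)\leq D$. So $u=\varphi_T-T\bar w-\varphi_0$ has $L^1$-norm $O(\log T)$ for both $\omega_0$ and $\omega_T$. Since $\Delta_{\omega_0}u\geq-n$ and $\Delta_{\omega_T}u\leq n$, Moser iteration gives $\operatorname{osc}(\varphi_T-\varphi_0)\leq C\log T$.

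Let $u_t$ be $\varphi_t-\varphi_0$ minus its mean for $\omega_0^n$. On $[0,T]$ we now have $|\partial_tu_t|\leq C$ and $|u_t|+|\log(\omega_t^n/\omega_0^n)|\leq C\log T$. The usual second order inequality \cite{Cao} is
$$(\partial_t-\Delta)\big(\log\operatorname{tr}_{\omega_0}\omega_t-Au_t\big)\leq C-\operatorname{tr}_{\omega_t}\omega_0.$$
The maximum principle gives $T^{-A'}\omega_0\leq\omega_t\leq T^{A'}\omega_0$ on $[0,T]$. By the interior estimate of Sherman and Weinkove \cite[Theorem 1.1]{ShW}, a bound $\Lambda^{-1}\omega_0\leq\omega_t\leq\Lambda\omega_0$ on $[T-1,T]$ bounds the curvature at time $T$ by $C$ times a fixed power of $\Lambda$.
\end{proof}

The next lemma is a metric counterpart of the volume bounds of Fujita \cite{Fj} and Liu \cite{Liu}. We prove it directly on the flow, so that we need not identify densities on $X$ with normalized volumes.

\begin{lemma}\label{dens}
Every $q\in X$ satisfies $\Theta(q)\geq c_1(M)^n/(n+1)^n$.
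\end{lemma}

\begin{proof}
Fix $\theta>\Theta(q)$ and a small $\varepsilon>0$. Let $d=d_{g(t)}(x_t,\cdot)$, with $x_t$ as in $(*)$. By \eqref{kato} and \cite[Theorem A]{CMT}, for small $\tau$ there is a function $0\leq\xi\leq C\sqrt\tau$ such that the metric $e^{2\xi}g(t)$, with weighted Laplacian $e^{-2\xi}\Delta_g$, satisfies the Bakry-\'Emery condition with curvature $-C\tau^{-1/2}$ and dimension $2n+C\sqrt\tau$. Let $b$ be half the squared distance from $x_t$ in this metric. If $\tau=\tau(\varepsilon)$ is small, Laplacian comparison gives, in the sense of distributions,
$$d^2/2\leq b\leq d^2,\qquad\Delta b\leq n(1+\varepsilon)+C_\varepsilon d.$$
Given a large number $\lambda_1$, we smooth $b$ by the heat flow for a short time. Then $b\geq0$, and these inequalities hold up to an error $\varepsilon/\lambda_1$.

For $1\leq\lambda\leq\lambda_1$, let $u_\lambda$ be the largest $\omega_t$-psh function below $\lambda b$. Put $\mu_\lambda=\MA(\varphi_t+u_\lambda)$ and $F(\lambda)=E(\varphi_t+u_\lambda)-E(\varphi_t)\geq0$. By \cite{BB}, $F'(\lambda)=\int b\,d\mu_\lambda$. By \cite{Be}, $u_\lambda$ is $C^{1,1}$, and $\mu_\lambda$ is the restriction of $\MA(\varphi_t+\lambda b)$ to the contact set, on which $\omega_t+\lambda\ddb b\geq0$. The arithmetic-geometric mean inequality gives
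$$\mu_\lambda\leq(1+\lambda\Delta b/n)_+^n\MA(\varphi_t).$$
Note that $\MA(\varphi_t)(B(x_t,r))=v(x_t,r)(r^2/2)^n/c_1(M)^n$. Put
$$s_0=(1+2\varepsilon)^{-1}\big(c_1(M)^n/\theta\big)^{1/n}.$$
By volume convergence, there is a $\lambda_0$, independent of $\lambda_1$, such that for $t$ large in terms of $\lambda_1$,
$$\mu_\lambda\{\lambda d^2/2<s\}\leq(s/s_0)^n\qquad(\varepsilon\leq s\leq s_0,\ \lambda_0\leq\lambda\leq\lambda_1).$$
Since $\mu_\lambda$ has mass one, $\lambda F'(\lambda)\geq\frac n{n+1}s_0-2\varepsilon$ on $[\lambda_0,\lambda_1]$. On the other hand, \eqref{ding} and (3) give
$$F(\lambda_1)\leq-\log\int e^{-\lambda_1b}d\nu+C\leq n\log\lambda_1+C'.$$
Letting $\lambda_1\to\infty$, we get $\frac n{n+1}s_0-2\varepsilon\leq n$. Now let $\varepsilon\to0$ and $\theta\to\Theta(q)$.
\end{proof}

\begin{lemma}\label{weak}
If $n=3$ and $\inf_X\Theta>1/2$, then $\Vol\{|Rm(g(t))|>\lambda\}\leq C\lambda^{-3}$ for all $\lambda>0$ and all large $t$.
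\end{lemma}

\begin{proof}
We use a simple case of the quantitative stratification of Cheeger and Naber \cite{CN}. By \eqref{kato} and \cite[Proposition 4.1]{CMT}, the volume ratio of $g(t)$ is almost monotone:
\begin{equation}\label{mono}
v(x,R)\leq v(x,r)+CR\qquad(2r\leq R\leq1).
\end{equation}
Together with volume convergence, this shows that every point of a limit in (A) with $r_i\to0$ has density at least $\inf_X\Theta>1/2$. If such a limit is a cone, it is smooth away from its vertex. Indeed, a tangent cone at any other point splits off a line. By (A) it is then $\C\times\C^2/\Gamma$, and its density $1/|\Gamma|$ forces $\Gamma$ to be trivial.

Consequently there is an integer $l$ with the following property. If $t\geq l$, $j\geq2l$ and
\begin{equation}\label{good}
|v(x,2^{-j-l})-v(x,2^{-j+l})|\leq1/l,
\end{equation}
then $|Rm|\leq l\,4^j$ on $\{2^{-j}\leq d(x,\cdot)\leq2^{1-j}\}$. Otherwise, counterexamples with $l\to\infty$, with distances rescaled by $2^j$, would converge to a space on which $v(x,\cdot)$ is constant, by \eqref{mono}. This space is a cone, so the convergence is smooth on the annulus, a contradiction.

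Call an integer $j$ with $2^{-j}\leq\diam M$ \emph{bad} for $x$ if $j<2l$ or \eqref{good} fails. By \eqref{mono} and (3), the sequence $j\mapsto v(x,2^{-j})$ has uniformly bounded variation. So each point has at most $C$ bad indices.

Let $W$ be an $r$-separated subset of $\{|Rm|>4lr^{-2}\}$. If $x,x'\in W$ and $2^{-j}\leq d(x,x')\leq2^{1-j}$, then $j$ is bad for $x$. By (3), any finite set $W'$ has a subset $W''$ with $\diam W''\leq\frac1{10}\diam W'$ and $|W''|\geq|W'|/C$. Each point of $W''$ is at distance between $\frac12\diam W'$ and $\diam W'$ from some point of $W'$. Starting from $W$ and iterating until one point remains, we find a point with at least $c\log|W|$ bad indices. Hence $|W|\leq C$, and $\Vol\{|Rm|>4lr^{-2}\}\leq Cr^6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The threefold $M$ is a general member of the Mori-Mukai family 2.26, and $c_1(M)^3=34$. By \cite[\S5.10]{ACC}, $M$ is K-semistable, and no smooth member of this family has a K\"ahler-Einstein metric. Since $(X,h)$ is a K\"ahler-Einstein degeneration of $M$, it must be singular. So \eqref{log} gives the lower bound.

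Lemma \ref{dens} gives $\Theta\geq34/64>1/2$ on $X$. A singular orbifold point has density at most $1/2$, so there is none. Finally, Lemmas \ref{poly} and \ref{weak} give, for large $t$,
$$\int_M|Rm|^3dv_t\leq C+\int_1^{t^A}3\lambda^2\Vol\{|Rm|>\lambda\}\,d\lambda\leq C'\log t.$$
Both bounds extend to $t\geq2$ after changing the constant, since no $g(t)$ is flat.
\end{proof}

\begin{remark}\label{opt}
Let $M$ be K-semistable with no K\"ahler-Einstein metric. Then $\int_0^\infty H^{1/2}dt=\infty$. Indeed, Pinsker's inequality gives $\|f\|_{L^1}\leq CH^{1/2}$, so otherwise $d_1(\varphi_0,\varphi_t)$ would be bounded. The proof of Lemma \ref{poly} would then make $\omega_t$ uniformly equivalent to $\omega_0$, and a subsequence would converge smoothly to a K\"ahler-Einstein metric on $M$. Thus $H(t)-H_\infty$ is not $O(t^{-2-\varepsilon})$ for any $\varepsilon>0$.
\end{remark}

\end{document}
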